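\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[Geodesic spheres with minimal area]{Geodesic spheres with minimal area and manifolds without conjugate points with minimal volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\begin{abstract}
We find the optimal lower bound for the area of a geodesic sphere in terms of the injectivity radius. If $R\leq \inj(M)/2$, then every sphere of radius $R$ in $M$ is at least as large as the boundary of the round hemisphere of intrinsic radius $R$, and equality characterizes the hemisphere. No curvature bound is assumed. For the volume of the ball we obtain the conjectured constant up to the factor $\frac{n-1}{n+1}$. We also show that a complete simply connected manifold without conjugate points cannot have asymptotic volume ratio less than one, and that it is flat if no ball about some fixed point has more than the Euclidean volume.
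\end{abstract}

\maketitle

\section{Introduction}

Berger's isoembolic inequality \cite{Be80} is a basic volume estimate which requires no assumption on the curvature.
It says that among closed Riemannian manifolds of given dimension and injectivity radius, the round sphere has the least volume.
Its proof averages an inequality of Berger and Kazdan \cite{BK80} over the whole unit tangent bundle, so it says nothing about the volume near a prescribed point.

The local problem was considered by Berger in dimensions two and three (see \cite{Be76} \cite{Be77}), and by Croke in all dimensions.
Let $\sigma_k$ be the volume of the unit $k$-sphere and $\omega_k$ the volume of the unit $k$-ball.
The round $n$-dimensional hemisphere of intrinsic radius $R$ has boundary area and volume
$$A_n(R)=\sigma_{n-1}\Bigl(\frac{2R}{\pi}\Bigr)^{n-1},\qquad V_n(R)=\frac{\sigma_n}{2}\Bigl(\frac{2R}{\pi}\Bigr)^{n}.$$

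\begin{thm}[Croke, \cite{Cr80}]\label{croke}
Let $M$ be a complete Riemannian $n$-manifold, $p\in M$ and $0<R\leq\inj(M)/2$. Put $\delta_n=\frac{\pi\sigma_{n-1}}{n\sigma_n}$. Then
$$\area(\partial B_p(R))\geq\delta_n^{\,n-1}A_n(R),\qquad \vol(B_p(R))\geq\delta_n^{\,n}V_n(R).$$
\end{thm}

Since $\delta_n\sim\sqrt{\pi/2n}$, these bounds miss the values of the hemisphere by a factor which is more than exponentially small.
To find the optimal constants is a long-standing problem, and the hemisphere is the expected extremal, see \cite{CK03} \cite{Cr09}.
When $n=2$, the sharp bound $4R$ for the length of the circle is elementary, because opposite points on it are at distance $2R$. For the disk, Croke \cite{Cr09} obtained the bound $\frac{8-\pi}{2}R^2$.
On closed manifolds there are also estimates on average over the center, see \cite{Cr84}.
To our knowledge, neither optimal constant has been determined for any $n\geq3$.

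Our first main result solves the problem for spheres.

\begin{thm}\label{thmA}
Let $M$ be a complete Riemannian manifold of dimension $n\geq2$, $p\in M$ and $0<R\leq\inj(M)/2$. Then
\begin{align}\label{1.1}
\area(\partial B_p(R))\geq\sigma_{n-1}\Bigl(\frac{2R}{\pi}\Bigr)^{n-1}.
\end{align}
Equality holds if and only if $B_p(R)$ is isometric to a round hemisphere.
\end{thm}

The range of radii is optimal too: on the unit sphere, (\ref{1.1}) fails for every $R>\pi/2$.

Our scheme resembles that of Huang's study \cite{Hu16} of minimal volume growth in $\mathrm{RCD}(0,N)$ spaces, which extends work of Sormani \cite{Sor98}.
There the measure is disintegrated along the rays of a Busemann function. An inequality for the density on each ray is integrated to an inequality for the areas of the level sets, and in the extremal case one recovers the Hessian of the function.

Without a curvature bound, the density on a ray has no monotonicity.
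We therefore disintegrate along all chords of the ball at once, and use a weighted Berger--Kazdan inequality on each of them.
To return to the level sets of $d(p,\cdot)$, we order the chords by their distance from $p$.
The rank of a chord in this order is constant along the geodesic flow, and it replaces Clairaut's integral on a manifold of revolution, see Lemma \ref{order}.
The outcome is a family of sharp inequalities for the areas of concentric spheres, see Proposition \ref{profile}.

The same inequalities give the following estimate for balls.

\begin{thm}\label{thmB}
Under the assumptions of Theorem \ref{thmA},
\begin{align}\label{1.2}
\vol(B_p(R))\geq\frac{n-1}{n+1}\,V_n(R).
\end{align}
\end{thm}

Thus the conjectured constant for balls is asymptotically correct as $n\to\infty$.
We do not know how to remove the factor $\frac{n-1}{n+1}$.
Integrating (\ref{1.1}) gives $\vol(B_p(R))\geq\delta_nV_n(R)$, which is better than (\ref{1.2}) for $n\leq3$; for example $\delta_3=\frac23$.
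For $n=2$ the bound in \cite{Cr09} is better than both.

Our last result concerns complete simply connected manifolds without conjugate points, for which $\inj(M)=\infty$.
One expects that
\begin{align}\label{1.3}
\liminf_{r\to\infty}\frac{\vol(B_p(r))}{\omega_nr^n}\geq1,
\end{align}
with equality only for $\mathbb{R}^n$.
This was proved by Croke \cite{Cr92} when $M$ covers a closed manifold, and by Bangert and Emmerich \cite{BE13} when $n=2$.
We obtain the Euclidean constant in every dimension, without a group action.

\begin{thm}\label{thmC}
Let $M$ be a complete simply connected Riemannian manifold of dimension $n\geq2$ without conjugate points, and let $p\in M$.
\begin{enumerate}
\item We have
$$\limsup_{r\to\infty}\frac{\vol(B_p(r))}{\omega_nr^n}\geq1.$$
If equality holds, then the ratio converges to $1$.
\item If $\vol(B_p(r))\leq\omega_nr^n$ for every $r>0$, then $M$ is isometric to $\mathbb{R}^n$.
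\end{enumerate}
\end{thm}

In particular (\ref{1.3}) holds whenever the limit exists.
We do not prove (\ref{1.3}) in general, nor that a limit equal to $1$ forces flatness.

Let us point out which ingredients are known.
The combination of Santal\'o's formula with the Berger--Kazdan inequality on a domain is due to Croke \cite{Cr80}. His sharp isoperimetric inequality, for a ball, is the case of a constant weight in Proposition \ref{profile}.
Lemma \ref{BK} is the Berger--Kazdan inequality after a change of parameter, and we prove it by the original argument (see Appendices D and E in \cite{Bes78}). Its scalar part is related to the reversed Hardy--Littlewood--Sobolev inequality \cite{DZ15}.
In $\mathbb{R}^n$, Proposition \ref{xray} is the sharp inequality for the X-ray transform, see Christ \cite{Ch14} and Drouot \cite{Dr14}.

\section{Preliminaries}

\subsection{Notation}
Put $\beta_k=\int_0^{\pi/2}\sin^k\theta\,d\theta$. We abbreviate $\sigma=\sigma_{n-1}$ and $\beta=\beta_{n-1}$, and we will use the elementary identities
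\begin{align}\label{wallis}
\frac{\sigma_n}{2}=\sigma\beta=\pi\omega_{n-1},\qquad (n-1)\beta\beta_{n-2}=\frac{\pi}{2}.
\end{align}

Until the end of Section \ref{sec4} we fix $p\in M$ and $0<R\leq\inj(M)/2$.
Let $\rho=d(p,\cdot)$ and let $B=\{\rho<R\}$.
For $0<r\leq R$ the level set $S_r=\rho^{-1}(r)$ is a smooth hypersurface. Define $f(r)>0$ and $F$ by
$$\area(S_r)=\sigma f(r)^{n-1},\qquad F=f(R).$$
So (\ref{1.1}) is the inequality $R\leq\pi F/2$.

Let $\Sigma_r$ be the set of all unit tangent vectors of $M$ with foot point in $S_r$.
It carries the product of the area measure of $S_r$ and the standard measure on the fibers. We write $|E|$ for the measure of $E\subset\Sigma_r$, so that $|\Sigma_r|=\sigma^2f(r)^{n-1}$.
Integrating these measures in $r$ gives the Liouville measure $\mathcal{L}$ on the unit tangent bundle $SB$.
For $v\in\Sigma_r$, define $\alpha(v)\in[0,\pi/2]$ by $\cos\alpha(v)=|\langle v,\nabla\rho\rangle|$.
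Projecting each fiber to $(\nabla\rho)^\perp$, we find
\begin{align}\label{cap}
\int_{\{v\in\Sigma_r:\,f(r)\sin\alpha\leq x\}}\cos\alpha=2\omega_{n-1}\sigma x^{n-1},\qquad 0\leq x\leq f(r).
\end{align}

\subsection{Chords and Santal\'o's formula}
A \emph{chord} is a unit speed geodesic $\gamma:[0,l]\to\overline{B}$ with endpoints in $S_R$ and $\gamma((0,l))\subset B$.
A geodesic segment of length $2R$ is minimizing, so it cannot have both endpoints in $B$.
Hence every $v\in SB$ is a velocity vector of exactly one chord, and every chord has length at most $2R$.

For fixed $r\in(0,R]$, the vectors whose geodesic is somewhere tangent to $S_r$ form an $\mathcal L$-null set, being a smooth image of a manifold of dimension $2n-2$. The vectors whose geodesic passes through $p$ also form a null set.

Let $\G$ be the set of chords which start transversally to $S_R$.
We identify a chord with its initial velocity, and let $\mu$ be the measure on $\G$ with density $\cos\alpha$ with respect to $|\cdot|$. Thus
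\begin{align}\label{total}
\mu(\G)=\omega_{n-1}\sigma F^{n-1}.
\end{align}
The invariance of the Liouville measure under the geodesic flow gives two standard formulas (see \cite{Sa76} \cite{Cr80}).
For every Borel function $\Psi\geq0$ on $SB$,
\begin{align}\label{santalo}
\int_{SB}\Psi\,d\mathcal{L}=\int_\G\int_0^{l(\gamma)}\Psi(\dot\gamma(t))\,dt\,d\mu(\gamma),
\end{align}
and for $0<r<R$ and every Borel set $E\subset\Sigma_r$,
\begin{align}\label{flux}
\int_E\cos\alpha=\int_\G\#\{t:\dot\gamma(t)\in E\}\,d\mu(\gamma).
\end{align}

\subsection{Jacobi tensors}
Fix a chord $\gamma:[0,l]\to\overline B$ and a parallel orthonormal frame of $\dot\gamma^\perp$.
Let $\mathcal R(t)$ be the symmetric matrix of the Jacobi operator, and let $A_s$ solve
$$A_s''+\mathcal RA_s=0,\qquad A_s(s)=0,\qquad A_s'(s)=I.$$
Then $J(s,t)=\det A_s(t)$ is the density of the volume in polar coordinates about $\gamma(s)$.
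Write $A=A_0$ and $q=\det A$.
So $q$ is the density on $\gamma$ in the disintegration of the volume along the rays of $d(\gamma(0),\cdot)$.
Since $l\leq\inj(M)$, it is positive on $(0,l)$. At each endpoint it vanishes to order at most $n-1$.

The matrix $A^TA'$ is symmetric, and differentiation shows that
$$A_s(t)=A(t)\Bigl(\int_s^t(A^TA)^{-1}\Bigr)A(s)^T,\qquad 0<s<t<l.$$
By Minkowski's determinant inequality,
\begin{align}\label{mink}
J(s,t)\geq q(s)q(t)\Bigl(\int_s^tq^{-\frac{2}{n-1}}\Bigr)^{n-1}.
\end{align}
Equality for all $s<t$ means that the matrices $A^TA$ are all proportional.

\section{Disintegration along chords}

\subsection{The density on a chord}

\begin{lem}\label{BK}
For every chord $\gamma$ and every bounded Borel function $g\geq0$ on $[0,l]$,
\begin{align}\label{3.1}
\int_0^l\int_s^l\bigl(g(s)g(t)\bigr)^{\frac{n+1}{2}}J(s,t)\,dt\,ds\geq\frac{\beta}{\pi^n}\Bigl(\int_0^lg\Bigr)^{n+1}.
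\end{align}
If equality holds for $g\equiv1$, then $\mathcal R\equiv(\pi/l)^2I$.
\end{lem}

\begin{proof}
After replacing $g$ by $g+\epsilon$, we may assume $\inf g>0$.
Let $L=\int_0^lg$. The function $\theta(t)=\frac{\pi}{L}\int_0^tg$ is a bi-Lipschitz map from $[0,l]$ onto $[0,\pi]$.
Define $\varphi$ on $(0,\pi)$ by
$$q(t)^{-\frac{2}{n-1}}\,dt=\frac{e^{\varphi(\theta)}}{\sin^2\theta}\,d\theta.$$
It is locally bounded and grows at most logarithmically at the endpoints, so $\varphi\in L^1(0,\pi)$.
For $0<a<b<\pi$, consider the probability measure
$$d\kappa_{a,b}=\frac{\sin a\sin b}{\sin(b-a)}\,\frac{d\theta}{\sin^2\theta}\qquad\text{on }[a,b].$$
By (\ref{mink}) and the substitution $a=\theta(s)$, $b=\theta(t)$, the left side of (\ref{3.1}) is at least
\begin{align}\label{3.2}
\Bigl(\frac L\pi\Bigr)^{n+1}\iint_{a<b}\sin^{n-1}(b-a)\Bigl(e^{-\frac{\varphi(a)+\varphi(b)}{2}}\int e^\varphi d\kappa_{a,b}\Bigr)^{n-1}da\,db.
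\end{align}
By Jensen's inequality, the last factor in the integrand is at least $e^{(n-1)Z}\geq1+(n-1)Z$, where
$$Z(a,b)=\int\varphi\,d\kappa_{a,b}-\frac{\varphi(a)+\varphi(b)}{2}.$$

We claim that $\iint_{a<b}\sin^{n-1}(b-a)Z(a,b)\,da\,db=0$.
Since $\int_0^\pi|\sin(b-a)|^{n-1}db=2\beta$ for every $a$, the second term of $Z$ contributes $-\beta\int_0^\pi\varphi$.
The first term contributes $\int_0^\pi\varphi(\theta)H(\theta)\sin^{-2}\theta\,d\theta$, where
$$H(\theta)=\int_0^\theta\int_\theta^\pi\sin^{n-2}(b-a)\sin a\sin b\,db\,da.$$
Differentiating, and substituting $b=\theta+z$ and $a=\theta+z-\pi$ in the two resulting integrals, we get
$$H'(\theta)=\sin\theta\int_0^\pi\sin^{n-2}z\,\sin(\theta+z)\,dz=2\beta\sin\theta\cos\theta.$$
Hence $H=\beta\sin^2\theta$, and the claim follows.
The same computation with $|\varphi|$ justifies the use of Fubini's theorem.
Finally $\iint_{a<b}\sin^{n-1}(b-a)\,da\,db=\pi\beta$, so (\ref{3.2}) is at least $\beta L^{n+1}/\pi^n$.

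Suppose equality holds for $g\equiv1$. Then $\varphi$ is constant, so $u=q^{1/(n-1)}$ is a multiple of $\sin(\pi t/l)$.
Equality also holds in (\ref{mink}). Since $A(t)/t\to I$ as $t\to0$, this gives $A^TA=u^2I$.
Differentiating and using the symmetry of $A^TA'$, we obtain $A'=(u'/u)A$.
Thus $A''=(u''/u)A=-(\pi/l)^2A$.
\end{proof}

For a function $g$ on $B$, write $Xg(\gamma)=\int_0^{l(\gamma)}g(\gamma(t))\,dt$.

\begin{prop}\label{xray}
For every bounded Borel function $g\geq0$ on $B$,
\begin{align}\label{3.3}
\int_\G(Xg)^{n+1}d\mu\leq\frac{\pi^n}{\beta}\Bigl(\int_Bg^{\frac{n+1}{2}}\,d\vol\Bigr)^2.
\end{align}
\end{prop}

\begin{proof}
Let $w=g^{(n+1)/2}$, and let $l^+(v)<2R$ be the time at which the geodesic with initial velocity $v\in SB$ first reaches $S_R$.
For $x\in B$, the map $(v,t)\mapsto\exp_x(tv)$ is injective on $\{0<t<l^+(v)\}$ and takes values in $B$. Hence
$$\int_Bw\geq\int_{S_xM}\int_0^{l^+(v)}w(\exp_x(tv))\,J_v(t)\,dt\,dv,$$
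where $J_v$ is the polar volume density at $x$ in the direction $v$.
Multiply by $w(x)$, integrate over $B$ and apply (\ref{santalo}). This gives
$$\Bigl(\int_Bw\Bigr)^2\geq\int_\G\int_0^l\int_s^lw(\gamma(s))w(\gamma(t))J(s,t)\,dt\,ds\,d\mu(\gamma),$$
and we conclude by Lemma \ref{BK}.
\end{proof}

\subsection{Ordering the chords}

For a chord $\gamma$, let $h(\gamma)=\min\rho\circ\gamma$. For $0\leq r\leq R$, let $N(r)=\mu(\{h<r\})$.

\begin{defn}
The \emph{rank} of a chord $\gamma$ is the number $c(\gamma)\in[0,F]$ given by
$$\omega_{n-1}\sigma\,c(\gamma)^{n-1}=N(h(\gamma)).$$
The rank $c(v)$ of a vector $v\in SB$ is the rank of its chord.
\end{defn}

A chord with $h=r$ is tangent to $S_r$, or passes through $p$ if $r=0$.
So $\mu(\{h=r\})=0$ for every $r$ by (\ref{santalo}).
Therefore $N\circ h$ is uniformly distributed on $[0,\mu(\G)]$, that is,
\begin{align}\label{law}
\mu(\{c\leq x\})=\omega_{n-1}\sigma x^{n-1},\qquad 0\leq x\leq F.
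\end{align}

For a metric $dr^2+f(r)^2g_{S^{n-1}}$ with $f'>0$, the rank is Clairaut's integral $f(\rho)\sin\alpha$.
In general $f(\rho)\sin\alpha$ is not constant along geodesics, but on each level set its distribution can be compared with that of the rank.

\begin{lem}\label{order}
Let $0<r<R$. Then $c\leq f(r)$ on $\Sigma_r$.
For $0<x<f(r)$, put $\chi=\sqrt{1-x^2/f(r)^2}$ and
$$E_{r,x}=\{v\in\Sigma_r:c(v)\leq x\},\qquad E^0_{r,x}=\{v\in\Sigma_r:f(r)\sin\alpha(v)\leq x\}.$$
Then
\begin{align}\label{3.5}
|E_{r,x}|-|E^0_{r,x}|\geq\int_{E_{r,x}\triangle E^0_{r,x}}|\cos\alpha-\chi|\geq0.
\end{align}
\end{lem}

\begin{proof}
Define $x_r\leq F$ by $N(r)=\omega_{n-1}\sigma x_r^{n-1}$.
The chord of a vector in $\Sigma_r$ has $h\leq r$, so $c\leq x_r$ on $\Sigma_r$.
A chord with $h<r$ meets $S_r$ at least twice. By (\ref{flux}) and (\ref{cap}),
$$2N(r)\leq\int_{\Sigma_r}\cos\alpha=2\omega_{n-1}\sigma f(r)^{n-1}.$$
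Hence $x_r\leq f(r)$, which proves the first assertion.

Write $E=E_{r,x}$ and $E^0=E^0_{r,x}$. We claim that
\begin{align}\label{3.6}
\int_E\cos\alpha\geq\int_{E^0}\cos\alpha.
\end{align}
If $x\geq x_r$, then $E=\Sigma_r$ and there is nothing to prove.
If $x<x_r$, a chord with $c\leq x$ satisfies $N(h)<N(r)$. So it has $h<r$, and at least two of its velocity vectors lie in $E$.
By (\ref{flux}) and (\ref{law}), the left side of (\ref{3.6}) is at least $2\omega_{n-1}\sigma x^{n-1}$, which is the right side by (\ref{cap}).

Since $E^0=\{\cos\alpha\geq\chi\}$, it follows from (\ref{3.6}) that
$$\int_{E\triangle E^0}|\cos\alpha-\chi|=\int_{E^0}(\cos\alpha-\chi)-\int_E(\cos\alpha-\chi)\leq\chi\bigl(|E|-|E^0|\bigr).$$
As $0<\chi<1$, this proves (\ref{3.5}).
\end{proof}

\subsection{The areas of the level sets}

From now on $\tau=\frac{n+1}{n-1}$. For a bounded Borel function $\eta$ on $[0,\infty)$, let
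$$\bar\eta(y)=\frac{1}{\beta_{n-2}}\int_0^{\pi/2}\eta(y\sin\alpha)\sin^{n-2}\alpha\,d\alpha$$
be the mean value of $\eta(y\sin\alpha)$ over a fiber of the unit tangent bundle.

\begin{prop}\label{profile}
Let $\eta:[0,\infty)\to[0,\infty)$ be nonincreasing and left continuous. Then
\begin{align}\label{3.7}
\int_0^R\bar\eta(f(r))^{\tau}f(r)^{n-1}dr\leq\beta\Bigl((n-1)\int_0^F\eta(x)^{\frac{n+1}{n}}x^{n-2}dx\Bigr)^{\frac{n}{n-1}}.
\end{align}
\end{prop}

\begin{proof}
Denote the left side by $I$, and the expression in parentheses by $W$.
Let $g=\bar\eta(f(\rho))^{2/(n-1)}$, so that $\int_Bg^{(n+1)/2}=\sigma I$.
Each nonempty set $\{\eta\geq t\}$ is a closed interval starting at $0$. Integrating Lemma \ref{order} over $t$, we obtain
$$\int_{\Sigma_r}\eta(c)\geq\int_{\Sigma_r}\eta(f(r)\sin\alpha)=\sigma^2f(r)^{n-1}\bar\eta(f(r)).$$
Multiplying by $g$ and integrating in $r$ gives
\begin{align}\label{3.8}
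\sigma^2I\leq\int_{SB}g\,\eta(c)\,d\mathcal L.
\end{align}
On the other hand, the rank is constant on each chord. By (\ref{santalo}), H\"older's inequality, (\ref{law}) and Proposition \ref{xray},
\begin{align}\label{3.9}
\int_{SB}g\,\eta(c)\,d\mathcal L=\int_\G\eta(c)\,Xg\,d\mu
&\leq(\omega_{n-1}\sigma W)^{\frac{n}{n+1}}\Bigl(\frac{\pi^n\sigma^2I^2}{\beta}\Bigr)^{\frac1{n+1}}\\
&=\sigma^2\bigl(\beta^{n-1}W^nI^2\bigr)^{\frac{1}{n+1}},\nonumber
\end{align}
where the last step uses (\ref{wallis}).
Since $I<\infty$, (\ref{3.8}) and (\ref{3.9}) give $I^{n-1}\leq\beta^{n-1}W^n$.
\end{proof}

Note that $f$ is not assumed to be monotone, and that the right side of (\ref{3.7}) depends on the metric only through the area of the outermost sphere.

We now choose weights for which the hemisphere gives equality. For $\lambda>0$ and $y>0$, let
$$\eta_\lambda(x)=\frac{\lambda^{1/2}}{(x^2+\lambda)^{n/2}},\qquad k_\lambda(y)=\frac{y^{n-1}}{(y^2+\lambda)^{(n+1)/2}},\qquad m_\lambda(y)=\frac{\beta\,y^n}{\lambda^{1/2}(y^2+\lambda)^{n/2}}.$$
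If $Q$ is a positive definite quadratic form on $\mathbb{R}^n$, the mean of $Q^{-n/2}$ over the unit sphere is $(\det Q)^{-1/2}$, as one sees by computing the volume of $\{Q\leq1\}$ in polar coordinates. Hence
\begin{align}\label{3.10}
\bar\eta_\lambda(y)=(y^2+\lambda)^{-\frac{n-1}{2}},\qquad \bar\eta_\lambda(y)^\tau y^{n-1}=k_\lambda(y).
\end{align}
The derivative of $x^{n-1}(x^2+\lambda)^{-(n-1)/2}$ is $(n-1)\lambda x^{n-2}(x^2+\lambda)^{-(n+1)/2}$, so
\begin{align}\label{3.11}
\beta\Bigl((n-1)\int_0^y\eta_\lambda(x)^{\frac{n+1}{n}}x^{n-2}dx\Bigr)^{\frac n{n-1}}=m_\lambda(y).
\end{align}
Thus Proposition \ref{profile} gives:

\begin{cor}\label{family}
For every $\lambda>0$,
\begin{align}\label{3.12}
\int_0^Rk_\lambda(f(r))\,dr\leq m_\lambda(F)<\beta\lambda^{-1/2}.
\end{align}
\end{cor}

We will integrate such inequalities in $\lambda$ by means of the identities
\begin{align}\label{3.13}
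\frac{n-1}{2}\int_0^\infty k_\lambda(y)\,d\lambda=1,\qquad\frac{n-1}{2}\int_0^\infty m_\lambda(y)\,d\lambda=\frac{\pi y}{2}.
\end{align}
The first is immediate. For the second, the substitution $\lambda=y^2\tan^2\theta$ gives the value $(n-1)\beta\beta_{n-2}\,y$, and we apply (\ref{wallis}).

\section{Geodesic spheres with minimal area}\label{sec4}

\subsection{The area of the sphere}

\begin{thm}[=Theorem \ref{thmA}]
We have $R\leq\pi F/2$, with equality if and only if $B$ is isometric to a round hemisphere.
\end{thm}

\begin{proof}
By (\ref{3.13}), Tonelli's theorem and Corollary \ref{family},
$$R=\frac{n-1}{2}\int_0^\infty\int_0^Rk_\lambda(f(r))\,dr\,d\lambda\leq\frac{n-1}{2}\int_0^\infty m_\lambda(F)\,d\lambda=\frac{\pi F}{2}.$$
A hemisphere clearly gives equality.

Conversely, suppose $R=\pi F/2$. Then $\int_0^Rk_\lambda(f)\,dr=m_\lambda(F)$ for a.e. $\lambda$.
Multiplying by $\lambda^{(n+1)/2}$ and letting $\lambda\to\infty$, we get
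\begin{align}\label{4.1}
\int_0^Rf^{n-1}dr=\beta F^n.
\end{align}
This is equality in Proposition \ref{profile} for $\eta\equiv1$, in which case $g\equiv1$.
So equality holds in (\ref{3.9}).
By the equality case of H\"older's inequality, $\mu$-almost all chords have the same length $l$.
By equality in Proposition \ref{xray}, $\mu$-almost all chords give equality in Lemma \ref{BK}.
Hence the Jacobi operator of $\mathcal L$-a.e. $v\in SB$ is $(\pi/l)^2I$, and by continuity $B$ has constant curvature $(\pi/l)^2$.

To compute $l$, take $\Psi\equiv1$ in (\ref{santalo}). With (\ref{total}) and (\ref{4.1}) this reads $\sigma^2\beta F^n=l\,\omega_{n-1}\sigma F^{n-1}$. So $l=\pi F$ by (\ref{wallis}).
Thus $B$ is a normal ball of radius $\pi F/2$ and constant curvature $F^{-2}$, that is, a hemisphere.
\end{proof}

\subsection{The volume of the ball}

To estimate the volume, we discard the chords whose rank exceeds a given number.

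\begin{prop}\label{trunc}
For every $x>0$,
\begin{align}\label{4.2}
R-\frac{\pi x}{2}\leq\tau\int_0^R\Bigl(1-\frac{x^2}{f(r)^2}\Bigr)_+^{1/2}dr.
\end{align}
\end{prop}

\begin{proof}
Let $\zeta_\lambda=\eta_\lambda1_{[0,x]}$ and $P_\lambda(y)=\bar\zeta_\lambda(y)/\bar\eta_\lambda(y)\in[0,1]$.
Proposition \ref{profile}, (\ref{3.10}) and (\ref{3.11}) give
$$\int_0^Rk_\lambda(f(r))P_\lambda(f(r))^\tau dr\leq m_\lambda(\min\{x,F\})\leq m_\lambda(x).$$
By (\ref{3.13}), $d\nu_y(\lambda)=\frac{n-1}{2}k_\lambda(y)\,d\lambda$ is a probability measure for every $y>0$.
We integrate the last inequality in $\lambda$, use $P^\tau\geq1-\tau(1-P)$, and obtain
\begin{align}\label{4.3}
R-\tau\int_0^R\int_0^\infty\bigl(1-P_\lambda(f(r))\bigr)\,d\nu_{f(r)}(\lambda)\,dr\leq\frac{\pi x}{2}.
\end{align}

If $y\leq x$, then $P_\lambda(y)=1$.
Suppose $y>x$, and let $\alpha_0=\arcsin(x/y)$. Then
$$1-P_\lambda(y)=\frac{\lambda^{1/2}(y^2+\lambda)^{\frac{n-1}{2}}}{\beta_{n-2}}\int_{\alpha_0}^{\pi/2}\frac{\sin^{n-2}\alpha\,d\alpha}{(y^2\sin^2\alpha+\lambda)^{n/2}}.$$
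Changing the order of integration and substituting $\lambda=zy^2\sin^2\alpha$, we find
\begin{align}\label{4.4}
\int_0^\infty\bigl(1-P_\lambda(y)\bigr)\,d\nu_y(\lambda)=\int_{\alpha_0}^{\pi/2}\psi(\alpha)\sin\alpha\,d\alpha,
\end{align}
where
$$\psi(\alpha)=\frac{n-1}{2\beta_{n-2}}\int_0^\infty\frac{z^{1/2}\,dz}{(1+z)^{n/2}(1+z\sin^2\alpha)}.$$
The same computation with $\alpha_0=0$ shows that $\int_0^{\pi/2}\psi(\alpha)\sin\alpha\,d\alpha=1$.
So $\psi$ has mean $1$ with respect to the probability measure $\sin\alpha\,d\alpha$ on $[0,\pi/2]$.
Since $\psi$ is decreasing, its mean over $[\alpha_0,\pi/2]$ is at most $1$.
Therefore (\ref{4.4}) is at most $\cos\alpha_0=\sqrt{1-x^2/y^2}$, and (\ref{4.2}) follows from (\ref{4.3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $x_0=2R/\pi$. Multiply (\ref{4.2}) by $x^{n-2}$ and integrate over $(0,x_0)$. Since
$$\int_0^y\Bigl(1-\frac{x^2}{y^2}\Bigr)^{1/2}x^{n-2}dx=(\beta_{n-2}-\beta_n)\,y^{n-1}=\frac{\beta_{n-2}}{n}\,y^{n-1},$$
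we obtain
$$\frac{\pi}{2}\,\frac{x_0^n}{n(n-1)}\leq\frac{\tau\beta_{n-2}}{n}\int_0^Rf^{n-1}dr.$$
By (\ref{wallis}), this says that $\tau\vol(B)\geq\sigma\beta x_0^n=V_n(R)$.
\end{proof}

\section{Manifolds without conjugate points with minimal volume growth}

In this section $M$ is complete, simply connected and has no conjugate points.
All its exponential maps are diffeomorphisms, so $f$ is defined on $(0,\infty)$ and the previous sections apply for every $R$.

\subsection{The asymptotic volume ratio}

Letting $R\to\infty$ in Corollary \ref{family}, we get
\begin{align}\label{5.1}
\int_0^\infty k_\lambda(f(r))\,dr\leq\beta\lambda^{-1/2}=\int_0^\infty k_\lambda(r)\,dr,
\end{align}
where the equality follows from the substitution $r=\lambda^{1/2}\tan\theta$.
The functions $k_\lambda$ are not monotone, so we first average them. Define $K$ on $(0,\infty)$ by
$$K(y^{n-1})=\int_0^\infty k_\lambda(y)e^{-\sqrt\lambda}\,d\lambda=\int_0^\infty(1+z)^{-\frac{n+1}{2}}e^{-y\sqrt z}\,dz.$$
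For $t>0$, the function $a\mapsto\exp(-ta^{1/(n-1)})$ decreases to $0$ and has positive second derivative. The same is therefore true of $K$, and
$$K(a)=\int_0^\infty(s-a)_+K''(s)\,ds.$$
Put
$$e_M(s)=\int_0^\infty\bigl(s-f(r)^{n-1}\bigr)_+dr,\qquad e_0(s)=\int_0^\infty(s-r^{n-1})_+\,dr.$$
Integrating (\ref{5.1}) against $e^{-\sqrt\lambda}d\lambda$, we obtain
\begin{align}\label{5.2}
\int_0^\infty e_MK''\,ds\leq\int_0^\infty e_0K''\,ds=2\beta.
\end{align}
Let $r_s=s^{1/(n-1)}$. Since $e_M(s)\geq\int_0^{r_s}(s-f^{n-1})\,dr$, we also have
\begin{align}\label{5.3}
e_M(s)\geq e_0(s)+\frac{\omega_nr_s^n-\vol(B_p(r_s))}{\sigma}.
\end{align}

\begin{proof}[Proof of Theorem \ref{thmC} (1)]
Suppose the upper limit is at most $1$. We have to show that the ratio converges to $1$.
Let $L_i\to\infty$, and let $M_i$ be $M$ with its distances divided by $L_i$.
The volume functions $v_i(r)=L_i^{-n}\vol(B_p(L_ir))$ of $M_i$ are nondecreasing, and $\limsup_iv_i(r)\leq\omega_nr^n$.
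By Helly's theorem, a subsequence converges pointwise to a nondecreasing function $v$ with $v(r)\leq\omega_nr^n$.

Both (\ref{5.2}) and (\ref{5.3}) hold for $M_i$. Fatou's lemma, applied to the nonnegative functions $e_{M_i}K''$, gives
$$\int_0^\infty\bigl(\omega_nr_s^n-v(r_s)\bigr)K''(s)\,ds\leq0.$$
Since $K''>0$, we have $v(r)=\omega_nr^n$ for a.e. $r$, and by monotonicity for every $r>0$.
In particular $v_i(1)\to\omega_n$ along the subsequence. As $L_i$ was arbitrary, the assertion follows.
\end{proof}

\subsection{The rigid case}

\begin{proof}[Proof of Theorem \ref{thmC} (2)]
By the assumption, (\ref{5.2}) and (\ref{5.3}), we have $\vol(B_p(r))=\omega_nr^n$ for every $r$. Hence $f(r)=r$.

We first show that $\rho\sin\alpha$ is constant along geodesics.
Let $c_R$ be the rank associated with the ball $B_p(R)$.
Consider the proof of Proposition \ref{profile} for this ball and $\eta=\eta_1$.
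By (\ref{3.10}), (\ref{3.11}) and (\ref{5.1}), we have $g=(1+\rho^2)^{-1}$, $W\leq1$, and $I=I_R\to\beta$ as $R\to\infty$.
By (\ref{3.9}), the difference $D_R$ between the two sides of (\ref{3.8}) satisfies
$$0\leq D_R\leq\sigma^2\Bigl((\beta^{n-1}I_R^2)^{\frac1{n+1}}-I_R\Bigr)\longrightarrow0.$$
On the other hand, $\eta_1(c)=\int_0^\infty|\eta_1'(x)|\,1_{\{c\leq x\}}\,dx$. So Lemma \ref{order} gives
$$D_R\geq\int_{SB_p(R)}\int_0^{\rho}w(v,x)\,\bigl|1_{\{c_R(v)\leq x\}}-1_{\{\rho\sin\alpha(v)\leq x\}}\bigr|\,dx\,d\mathcal L(v),$$
where
$$w(v,x)=\frac{|\eta_1'(x)|}{1+\rho^2}\,\Bigl|\cos\alpha(v)-\sqrt{1-x^2/\rho^2}\Bigr|.$$
The weight $w$ does not depend on $R$, and it is positive almost everywhere on $\{0<x<\rho\}$.
Hence the difference of the two indicator functions tends to $0$ in measure on every bounded part of this set.
Both $c_R$ and $\rho\sin\alpha$ take values in $[0,\rho]$, so the integral of the absolute value of this difference over $x\in(0,\rho)$ is $|c_R-\rho\sin\alpha|$.
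We conclude that
$$c_R\to\rho\sin\alpha\qquad\text{in }L^1_{loc}(SM,\mathcal L).$$

Let $\Phi_t$ be the geodesic flow. For fixed $t$, the identity $c_R\circ\Phi_t=c_R$ holds on any given compact subset of $SM$ once $R$ is large.
Since $\Phi_t$ preserves $\mathcal L$, the function $\rho\sin\alpha$ is invariant under $\Phi_t$ almost everywhere.

Now let $b=\rho^2/2$, a smooth function on $M$. We have
$$\rho^2\sin^2\alpha(v)=2b-db(v)^2.$$
This function is smooth on $SM$, so it is invariant under $\Phi_t$ everywhere.
Differentiating along the flow gives
$$db(v)\bigl(1-\mathrm{Hess}(b)(v,v)\bigr)=0\qquad\text{for all }v\in SM.$$
The vectors with $db(v)\neq0$ are dense, so $\mathrm{Hess}(b)$ equals the metric tensor.
Write the metric as $dr^2+g_r$ in polar coordinates about $p$. Then $\partial_rg_r=2\,\mathrm{Hess}(\rho)=\frac2rg_r$.
So $r^{-2}g_r$ is independent of $r$, and letting $r\to0$ shows that it is the round metric.
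Thus $\exp_p$ is an isometry from $\mathbb{R}^n$ onto $M$.
\end{proof}

\end{document}
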